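\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{bthm}{Theorem}
\newtheorem{bconj}[bthm]{Conjecture}
\newtheorem{bques}[bthm]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\vN}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\Per}{\operatorname{Per}}

\title{Topologically slice fibered knots are homotopy-ribbon,\\ with an application to torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

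\begin{document}
\maketitle

\begin{abstract}
Casson and Gordon proved that the monodromy of a fibered homotopy-ribbon knot extends over a handlebody.
We prove the same conclusion for every topologically slice fibered knot.
Thus the topological slice-ribbon conjecture holds for fibered knots, and a topologically slice fibered knot is smoothly slice in a homotopy $4$-ball.
This classifies fibered knots up to topological concordance.
In particular, every fibered knot concordant to a torus knot is the end of a strongly homotopy-ribbon concordance from it, which answers a homotopy version of a question of Daemi and Scaduto for fibered knots.
The method is to construct a Kleinian group from the $\ell^2$-cohomology of the slice disk exterior and to fill its cusps equivariantly.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background}
A smooth concordance is ribbon if its height function has no local maxima.
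The Slice-Ribbon conjecture predicts that a knot concordant to the unknot $U$ is the end of a ribbon concordance from $U$.
Daemi and Scaduto asked whether torus knots share this property.

\begin{bconj}[{\cite[Question 2]{DS}, \cite[Conjecture 2]{Imo}}]\label{DSconj}
If $K$ is smoothly concordant to $T_{p,q}$, then some ribbon concordance runs from $T_{p,q}$ to $K$.
\end{bconj}

Singular instanton homology provides evidence for this. Imori proved the following, extending the traceless case treated in \cite{DS}.

\begin{bthm}[\cite{Imo}]\label{Imori}
Every $SU(2)$-representation of the group of $T_{p,q}$ extends over the complement of every smooth concordance starting at $T_{p,q}$.
\end{bthm}

Theorem \ref{Imori} confirms a consequence of Conjecture \ref{DSconj}, but it does not replace a given concordance by a better one.
Such a construction is missing even for the unknot.
A slice disk is \emph{homotopy-ribbon} if the knot group surjects onto the group of the disk complement.
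The Slice-Ribbon conjecture divides into two problems \cite[Problem 4.22]{Kir}: whether slice knots are homotopy-ribbon, and whether homotopy-ribbon knots are ribbon.
For locally flat disks, the first is called the topological slice-ribbon conjecture; see \cite{DG}.

For fibered knots, homotopy-ribbon disks are well understood.
The \emph{closed monodromy} of a fibered knot is the monodromy of its $0$-surgery.

\begin{bthm}[\cite{CG}]\label{CG}
A fibered knot in $S^3$ is homotopy-ribbon in a homotopy $4$-ball if and only if its closed monodromy extends over a handlebody.
\end{bthm}

Miyazaki \cite{Miy}, Baker \cite{Bak} and Agol--Ren \cite{AR} drew strong conclusions from this theorem.
As statements about concordance, their conclusions are conditional on the Slice-Ribbon conjecture.
Sliceness has been treated by separate arguments for particular knots, such as the sums of iterated torus knots in \cite{CKP} and, in the smooth category, the $(2,1)$-cable of the figure-eight knot \cite{DKMPS}.

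\begin{bques}\label{Ques}
Can ``homotopy-ribbon'' be replaced by ``slice'' in Theorem \ref{CG}?
\end{bques}

We show that it can, even for locally flat disks. The proof has three ingredients.

The first is the Dirichlet principle.
Hilbert and Koebe uniformized planar Riemann surfaces by meromorphic functions with one pole and least energy; see \cite{AS}.
We apply their idea to a disconnected covering of the fiber, with boundary conditions supplied by $\ell^2$-cocycles of the slice disk group.
Poincar\'e duality takes the place of planarity, and the result is a Kleinian group.

The second is Milnor's duality for infinite cyclic coverings \cite{Mil}, with the solvable coefficient systems of Cochran--Orr--Teichner \cite{COT}.
The cusps of our Kleinian group are invisible to $\ell^2$-cohomology, and the monodromy might rotate or twist them.
We use duality over group rings to find an invariant slope on each cusp.

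The third is Bonahon's method of studying a surface diffeomorphism through the characteristic decomposition of a $3$-manifold over which it extends \cite{Bon}.

\subsection{Summary of Results}
All manifolds are oriented, and all diffeomorphisms preserve orientation. Our main theorem answers Question \ref{Ques}.

\begin{thm}\label{main}
Let $h$ be a diffeomorphism of a closed connected surface $F$.
If the mapping torus of $h$ bounds a compact topological $4$-manifold $W$ with $H_*(W;\Z)\cong H_*(S^1;\Z)$, then $h$ extends over a handlebody.
\end{thm}

Following \cite{AR}, we write $J\le_hK$ if there is a \emph{strongly homotopy-ribbon concordance} from $J$ to $K$.
This is a smooth concordance in a homotopy $S^3\times[0,1]$ whose exterior is built on the exterior of $J$ with handles of index $1$ and $2$.

\begin{thm}\label{equiv}
For a fibered knot $K\subset S^3$, the following are equivalent.
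\begin{enumerate}
\item $K$ is topologically slice.
\item $K$ bounds a locally flat disk in a topological integral homology $4$-ball.
\item The closed monodromy of $K$ extends over a handlebody.
\item $U\le_hK$. In particular, $K$ is smoothly slice in a homotopy $4$-ball.
\item $K$ bounds a locally flat homotopy-ribbon disk in $B^4$.
\end{enumerate}
\end{thm}

Hence a fibered knot which is topologically but not smoothly slice would disprove the smooth $4$-dimensional Poincar\'e conjecture; compare \cite[Conjecture 1.16]{DG}.

A fibered knot is \emph{minimal} if it is minimal for $\le_h$. We write $-J$ for the reversed mirror of $J$.

\begin{thm}\label{structure}
Every fibered knot $K\subset S^3$ is topologically concordant to exactly one minimal fibered knot $J$, and $J\le_hK$.
The subgroup of the topological concordance group generated by fibered knots is a direct sum of cyclic groups, one for each pair $\{J,-J\}$ of prime minimal fibered knots.
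The summand is $\Z/2$ if $J=-J$, and $\Z$ otherwise.
Topological concordance of fibered knots is algorithmically decidable.
\end{thm}

For torus knots we obtain the following form of Conjecture \ref{DSconj}.

\begin{thm}\label{torus}
If a fibered knot $K$ is topologically concordant to $T_{p,q}$, then $T_{p,q}\le_hK$.
\end{thm}

We do not know whether these concordances can be made ribbon, so Conjecture \ref{DSconj} itself remains open.
The next result places no condition on the knot at the other end. For ribbon concordances it is due to Gordon \cite{Gor}.

\begin{thm}\label{inject}
The group of a minimal fibered knot $J$ injects into the group of the complement of every locally flat concordance from $J$ to any knot.
\end{thm}

Theorem \ref{main} is proved in three steps.
The first concerns only groups.
The division ring $\D(G)$ is recalled in Section \ref{sec:l2}.
A homomorphism $\pi_1F\to G$ is \emph{Lagrangian} if the $\ell^2$-cohomology of $G$ restricts to a Lagrangian subspace on $F$; see Definition \ref{deflag}.

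\begin{thm}\label{unif}
Let $F$ be a closed connected surface of genus at least $2$, let $G$ be a countable locally indicable group, and let $\phi:\pi_1F\to G$ be Lagrangian.
There is a compact connected irreducible $3$-manifold $N$ with $\partial N=F\sqcup T$, where $T$ is a possibly empty union of incompressible tori, and an injection $\pi_1N\to G$ extending $\phi$, with the following properties.
\begin{enumerate}
\item If $\theta\in\operatorname{Aut}(G)$ and a based diffeomorphism $h$ of $F$ satisfy $\theta\phi=\phi h_*$, then $h$ extends to a diffeomorphism of $N$ inducing $\theta|_{\pi_1N}$.
\item For each $a\in H_1(N,F;\Z G)$ there is $u\in H^2(G;\Z G)$ which vanishes in $H^2(G;\D(G))$ and restricts on $N$ to the Poincar\'e dual of $a$.
\end{enumerate}
\end{thm}

\begin{thm}\label{fill}
Under the hypotheses of Theorem \ref{main}, $h$ extends to a compact connected $3$-manifold $N'$ with $\partial N'=F$ so that $h_*-1$ is invertible on $H_1(N';\Z)$.
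Moreover, the kernel of $\pi_1F\to\pi_1W$ dies in $\pi_1N'$.
\end{thm}

\begin{thm}\label{handle}
Let $h$ be a diffeomorphism of a compact connected $3$-manifold $N$ with connected nonempty boundary.
If $h_*-1$ is invertible on $H_1(N;\Z)$, then $h|_{\partial N}$ extends over a handlebody.
\end{thm}

\subsection{Outline of the paper}
Section \ref{sec:l2} collects the facts on $\ell^2$-cohomology that we need.
Theorems \ref{unif}, \ref{fill} and \ref{handle} are proved in Sections \ref{sec:klein}, \ref{sec:fill} and \ref{sec:handle}.
Section \ref{sec:app} contains the proof of the main theorem and its applications.
The appendix proves an algebraic result (Theorem \ref{inter}) used in Section \ref{sec:klein}.

\section{Background on $\ell^2$-cohomology}\label{sec:l2}
\subsection{The division ring of a locally indicable group}
A general reference is \cite{Luck}.
Let $G$ be a countable group.
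As a coefficient module, $\ell^2G$ carries the action $(s\xi)(g)=\xi(gs)$.
These operators generate the von Neumann algebra $\vN(G)$.
Its ring of affiliated operators $\U(G)$ contains $\ell^2G$ as a submodule, and $\D(G)$ denotes the division closure of $\C G$ in $\U(G)$.
Left translations commute with $\vN(G)$, and closed subspaces invariant under them have a von Neumann dimension.
The group $G$ is \emph{locally indicable} if each nontrivial finitely generated subgroup maps onto $\Z$.

\begin{thm}[{\cite[Theorems 1.1 and 1.5]{JL}}]\label{JL}
Let $G$ be locally indicable.
Then $\D(G)$ is a division ring, and the rank over $\D(G)$ of a matrix over $\C G$ is its von Neumann rank.
If $K_n$ is a descending chain of normal subgroups with trivial intersection, the von Neumann ranks over $G/K_n$ converge to this rank.
\end{thm}

The same convergence holds for the rank of a map on homology induced by a chain map of finite free complexes, since this rank is an alternating sum of ranks of block matrices.
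If the groups $G/K_n$ are locally indicable, the ranks are integers and hence eventually constant.

The following is proved in the appendix.

\begin{thm}\label{inter}
If $G$ is locally indicable and $A\le G$, then $\D(G)\cap\U(A)=\D(A)$.
\end{thm}

\subsection{Rational subspaces}
From now on $G$ is locally indicable.
A subspace of $(\ell^2G)^k$ is \emph{rational} if, after permuting coordinates, it is the graph of the closed operator given by a matrix over $\D(G)$.

Let $F$ be a closed connected surface of genus $g$, with standard generators $s_1,\dots,s_{2g}$ of $\pi_1F$, and let $\phi:\pi_1F\to G$ be a homomorphism.
Let $V_\phi\subset(\ell^2G)^{2g}$ be the closure of the set of vectors $(b(\phi s_i))_i$, where $b:G\to\ell^2G$ runs over all $1$-cocycles.
Let $L_\phi$ be its image in the reduced cohomology $\overline H^1(F;\ell^2G)$.

\begin{dfn}\label{deflag}
We call $\phi$ Lagrangian if $L_\phi$ is its own annihilator for the cup product pairing.
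\end{dfn}

\begin{lem}\label{rational}
The subspace $V_\phi$ is rational, and $\dim L_\phi$ is the rank of $H_1(F;\D(G))\to H_1(G;\D(G))$.
\end{lem}
\begin{proof}
The $\D(G)$-valued cocycles restrict to a subspace of $\D(G)^{2g}$, which is the graph of a matrix $\Phi$.
The equations of this graph are linear combinations of cocycle identities.
So they hold for all $\U(G)$-valued cocycles, and in particular for $\ell^2G$-valued ones.
Conversely, since $G$ is countable, a $\U(G)$-valued cocycle becomes $\vN(G)$-valued after right multiplication by a projection of trace arbitrarily close to $1$, as in \cite{PT}.
Hence $V_\phi$ is the graph of $\Phi$. Dividing by coboundaries gives the second statement.
\end{proof}

The next lemma is a variant of the finite rank commutators in \cite{Lin}.

\begin{lem}\label{cut}
Let $V$ be rational and let $C\le G$.
Let $X\subset G$ be left $C$-invariant, and suppose that for each $s\in G$ the symmetric difference of $X$ and $Xs$ lies in finitely many cosets $Cg$.
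Then $\{v\in V\mid 1_Xv\in V\}$ has finite codimension in $V$ as a Hilbert $C$-module.
\end{lem}
\begin{proof}
A matrix over $\D(G)$ has the form $M_1M_2^{-1}M_3$ with each $M_i$ over $\C G$ \cite[Chapter 4]{Cohn}.
So $V$ is the closure of the image, under a coordinate projection, of the kernel of a matrix $M$ over $\C G$.
On $\ker M$ we have $M(1_Xx)=[M,1_X]x$, and this commutator takes values in a Hilbert $C$-module of finite dimension.
Thus $1_Xx\in\ker M$ for all $x$ in a submodule of finite codimension.
\end{proof}

\subsection{Dirichlet functions}
A function $\xi:G\to\C$ is \emph{Dirichlet} if $s\xi-\xi\in\ell^2G$ for every $s\in G$.
The maps $s\mapsto s\xi-\xi$ are exactly the $\ell^2G$-valued cocycles.

Fix a metric on $F$.
Let $\Omega\to F$ be the possibly disconnected $G$-covering defined by $\phi$, with base point $x_0$.
For $u\in W^{1,2}_{\rm loc}(\Omega)$, let $\bar u(g)$ be the mean of $u$ over a disk of small fixed radius about $gx_0$.
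We call $u$ \emph{Dirichlet} if $du\in L^2$ and $\bar u$ is Dirichlet.
This condition ties together the different components of $\Omega$.
Let $\E$ be the $L^2$-closure of the set of differentials of Dirichlet functions.

If $u$ is Dirichlet and $\kappa\in C_c^\infty(\C)$, then $\kappa\circ u$ is Dirichlet.
Indeed, $\overline{\kappa\circ u}-\kappa\circ\bar u\in\ell^2G$ by the Poincar\'e inequality.

Let $\eta$ be a closed $L^2$ one-form on $\Omega$.
Continue a primitive of $\eta$ along the lift of $s_i$ starting at $gx_0$, and take the difference of its means at the two ends.
As $g$ and $i$ vary, this gives a vector $\Per(\eta)\in(\ell^2G)^{2g}$.
The bounded map $\Per$ induces the de Rham isomorphism on reduced cohomology \cite{Dod}.
By a partition of unity, every Dirichlet function on $G$ agrees modulo $\ell^2G$ with some $\bar u$.
Since $\E\supset dC_c^\infty(\Omega)$, we obtain
\begin{equation}\label{per}
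\eta\in\E\iff\Per(\eta)\in V_\phi .
\end{equation}
If $\phi$ is Lagrangian, then $\E$ is its own annihilator for $\int\eta\wedge\eta'$. Equivalently,
\begin{equation}\label{hodge}
L^2(\Omega;T^*\Omega\otimes\C)=\E\oplus *\E
\end{equation}
is an orthogonal decomposition.

\section{Kleinian groups from Lagrangian homomorphisms}\label{sec:klein}
In this section we prove Theorem \ref{unif}.
We repeatedly use the following elementary fact: a locally integrable function $m$ on a connected surface is almost everywhere constant if $\int m\,d\kappa\wedge d\lambda=0$ for all test functions $\kappa,\lambda$.

\subsection{The uniformizing map}
Let $\E(\hC)$ be the space of closed $L^2$ one-forms on the Riemann sphere.
It is the closure of $dC_c^\infty(\C)$, and its orthogonal complement is $*\E(\hC)$.

\begin{prp}\label{map}
For each $p\in\Omega$ there are a union of components $\Omega_p\ni p$ and an injective holomorphic map $f:\Omega_p\to\hC$, with image of full measure, such that
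\[1_{\Omega_p}\E=f^*\E(\hC)\subset\E .\]
\end{prp}
\begin{proof}
Take a holomorphic coordinate $z$ centered at $p$, and put $\sigma=\chi/z$ for a cut-off function $\chi$.
The operator $*$ acts on $(0,1)$-forms by a scalar.
So by \eqref{hodge} every $L^2$ form of type $(0,1)$ is the $(0,1)$-part of an element of $\E$.
Choose $\eta\in\E$ such that $\omega=d\sigma+\eta$ has type $(1,0)$.
Then $\omega$ is a meromorphic differential whose only pole is $p$.

Choose smooth Dirichlet functions $u_k$ with $du_k\to\eta$ and with mean zero on a disk about $p$.
Pass to a subsequence such that, on each component, $u_k$ either converges in $W^{1,2}_{\rm loc}$ and almost everywhere, or tends to $\infty$ almost everywhere.
Let $f$ be the limit of $f_k=\sigma+u_k$.
On each component, either $f\equiv\infty$ or $f$ is meromorphic with $df=\omega$.
Let $\Omega_p$ be the union of the components where $f$ is nonconstant.
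Using a cut-off function, we may arrange that $f_k=f$ on any given compact subset of $\Omega_p$, and we do so near $p$.

For $\kappa\in C_c^\infty(\C)$, the function $\kappa\circ f_k$ is Dirichlet and vanishes on a fixed neighborhood of $p$.
By dominated convergence,
\begin{equation}\label{chain}
d(\kappa\circ f_k)\longrightarrow 1_{\Omega_p}f^*d\kappa\quad\text{in }L^2 .
\end{equation}
So these limits lie in $\E$.
Let $m(w)$ be the number of preimages of $w\in\C$ in $\Omega_p$.
The preimages outside a small disk about $p$ contribute an integrable function, because $\omega$ is $L^2$ there.
The disk contributes a bounded function equal to $1$ near $\infty$.
Since $\E$ is isotropic,
\[\int_\C m\,d\kappa\wedge d\lambda=\int_{\Omega_p}f^*d\kappa\wedge f^*d\lambda=0 .\]
Hence $m$ is almost everywhere constant, and the constant is $1$.
As $f$ is open on $\Omega_p$, it is injective there.

The $L^2$ forms on $\Omega_p$ are therefore the sum of $f^*\E(\hC)\subset\E$ and $*f^*\E(\hC)\subset\E^\perp$.
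This gives the stated equality.
\end{proof}

Put $\Omega_0=\Omega_{x_0}$, and let $\Pi\le G$ be its stabilizer. It contains $\phi(\pi_1F)$.

\begin{prp}\label{klein}
The set $\Omega_0$ is the smallest union of components containing $x_0$ whose indicator function preserves $\E$.
The map $f$ conjugates $\Pi$ to a Kleinian group, and $\Omega_0/\Pi=F$.
Every $\theta$ as in Theorem \ref{unif}(1) preserves $\Pi$.
\end{prp}
\begin{proof}
An indicator function preserving $\E$ also preserves $f^*\E(\hC)$, so it is constant on $\Omega_p$.
This proves the first statement, and the analogous statement for every $p$.
Thus the sets $\Omega_p$ form a $G$-invariant partition of $\Omega$, and $\Omega_0/\Pi=F$.
The diffeomorphism $h$ has a $\theta$-equivariant bi-Lipschitz lift fixing $x_0$.
This lift preserves Dirichlet functions, hence $\E$ and $\Omega_0$. So $\theta(\Pi)=\Pi$.

It remains to show that two maps $f,f'$ on $\Omega_0$ as in Proposition \ref{map} differ by a M\"obius transformation, since we can then take $f'=f\circ g$ for $g\in\Pi$.
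Normalize both to have principal part $1/z$ at $x_0$.
Then $df-df'$ lies in $\E$ and has type $(1,0)$, so it lies in $\E\cap*\E=0$.
Hence $f'=f+c$ with $c$ locally constant, and we may assume that $c=0$ on the component of $x_0$.
Let $w\ne\infty$ be a value of $f$ on this component.
The same argument gives $d(f-w)^{-1}=d(f+c-w)^{-1}$ on $\Omega_0$, which forces $c=0$.
\end{proof}

We now identify $\Omega_0$ with its image in $\hC$.

\subsection{Finiteness results}
\begin{lem}\label{fg}
The group $\Pi$ is finitely generated, and $V_0=V_\phi\cap(\ell^2\Pi)^{2g}$ is rational over $\Pi$.
\end{lem}
\begin{proof}
Write $V_\phi$ as the graph of a matrix $\Phi$ over $\D(G)$.
Multiplication by $1_\Pi$ preserves $V_\phi$, so it commutes with the orthogonal projection onto $V_\phi$.
Hence this projection has entries in $\vN(\Pi)$, and $\Phi$ has entries in $\U(\Pi)$.
By Theorem \ref{inter} they lie in $\D(\Pi)$.
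They therefore lie in $\D(\Pi_1)$ for some finitely generated $\Pi_1$ with $\phi(\pi_1F)\le\Pi_1\le\Pi$.
Then $1_{\Pi_1}$ preserves $V_\phi$.
By \eqref{per} and the minimality of $\Omega_0$, we get $\Pi_1=\Pi$.
\end{proof}

By the relative core theorem \cite{McC}, the manifold $(\mathbb H^3\cup\Omega_0)/\Pi$ has a compact irreducible core $N$ containing its boundary $F$.
The preimage of $F$ in the universal cover $\widetilde N$ is $\Omega_0$.
We must show that the other boundary components of $N$ are tori.

\begin{lem}\label{parabolic}
Let $N_1\to N$ be a connected finite covering, and let $F_1$ be the preimage of $F$.
Let $\Sigma\subset N_1$ be a connected, oriented, properly embedded, $\pi_1$-injective surface.
Then the class of $\partial\Sigma\cap F_1$ in $H_1(N_1;\Z)$ is a sum of classes of parabolic elements.
\end{lem}
\begin{proof}
Let $\widetilde\Sigma\subset\widetilde N$ be a lift, with stabilizer $C\cong\pi_1\Sigma$, and put $\ell=\partial\widetilde\Sigma\cap\Omega_0$.
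Let $m:\Omega_0\to\{0,1\}$ be the indicator function of one side of $\widetilde\Sigma$.
It is defined almost everywhere on $\hC$.
The domain of discontinuity $\Omega(C)$ contains $\Omega_0$, and $\ell$ is closed in it because $\ell/C$ is compact.
We claim that $m$ agrees almost everywhere with a locally constant function on $\Omega(C)\setminus\ell$.

Let $\Delta$ be a small disk, relatively compact in $\Omega(C)\setminus\ell$, whose $C$-translates are disjoint.
Let $\E_\Delta\subset\E(\hC)$ be the Hilbert $C$-module generated by $dC_c^\infty(\Delta)$.
For $\eta\in\E_\Delta$, the form $m\eta$ is closed on $\Omega_0$.
Put $X=\{g\in\Pi\mid m(gx_0)=1\}$.
Since $\Sigma$ is compact, $X$ satisfies the hypothesis of Lemma \ref{cut}, and $\Per(m\eta)-1_X\Per(\eta)$ is supported on a fixed finite union of $C$-orbits.
By Lemmas \ref{cut} and \ref{fg}, $\Per(m\eta)\in V_0$ for all $\eta$ in a submodule $\E'\subset\E_\Delta$ of finite codimension.
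For such $\eta$, \eqref{per} shows that $m\eta\in\E(\hC)$. Thus $dm\wedge\eta=0$ as a distribution on $\Delta$.

Suppose that $m$ is not constant on $\Delta$. Then $dm$ has infinite support.
For any $k$ we can therefore find test functions $\kappa_1,\dots,\kappa_k$ on $\Delta$ with disjoint supports and $dm\wedge d\kappa_i\ne0$.
Their differentials generate a Hilbert $C$-module of dimension $k$ which meets $\E'$ trivially.
This is impossible for large $k$, and the claim follows.

Hence $\ell/C$ is the oriented boundary of the region $\{m=1\}/C$ in $\Omega(C)/C$.
By the Ahlfors finiteness theorem \cite{Ahl}, or directly when $C$ is elementary, $\Omega(C)/C$ is a compact surface with finitely many parabolic punctures.
The lemma follows.
\end{proof}

\begin{prp}\label{tori}
All components of $T=\partial N\setminus F$ are tori.
\end{prp}
\begin{proof}
The group $\Pi$ has finitely many conjugacy classes of maximal parabolic subgroups \cite{Sul}.
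Let $N_1$ run through a residual tower of finite regular coverings of $N$.
The parabolic classes then span a subspace of $H_1(N_1;\Q)$ of dimension $o([\Pi:\pi_1N_1])$.
Every class in $H^1(N_1;\Z)$ is dual to a union of $\pi_1$-injective surfaces.
So by Lemma \ref{parabolic} the same bound holds for the rank of
\[H^1(N_1;\Q)\to H^1(F_1;\Q)\cong H_1(F_1;\Q)\to H_1(N_1;\Q).\]
By Theorem \ref{JL}, the image of $H^1(\Pi;\ell^2\Pi)$ in $\overline H^1(F;\ell^2\Pi)$ is isotropic.

By Thurston's uniformization theorem \cite{Mor,CM}, the core $N$ also has a geometrically finite structure whose conformal boundary consists of all non-torus components of $\partial N$.
Let $\Omega'\subset\hC$ be the preimage of $F$ for this new action of $\Pi$.
In the chordal metric, $\sum_g|g'(z)|^2$ converges locally uniformly on $\Omega'$, and $|gz-gw|^2=|g'(z)||g'(w)||z-w|^2$.
Hence every smooth function on $\hC$ restricts to a Dirichlet function on the $\Pi$-covering $\Omega'\to F$.
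Isotropy gives $\int_{\Omega'}d\kappa\wedge d\lambda=0$ for all smooth $\kappa,\lambda$.
So $\Omega'$ has full measure, and $F$ is the whole conformal boundary.
\end{proof}

The tori are incompressible and correspond to the conjugacy classes of maximal $\Z^2$ subgroups of $\Pi$.
Given $\theta$ and $h$, there is therefore a homotopy equivalence of $N$ which induces $\theta|_\Pi$, equals $h$ on $F$, and is a diffeomorphism on $T$.
By Waldhausen's theorem \cite[Theorem 13.6]{Hem}, it is homotopic relative to $\partial N$ to a diffeomorphism.
This proves Theorem \ref{unif}(1).

\subsection{The construction of integral cocycles}
\begin{proof}[Proof of Theorem \ref{unif}(2)]
Let $N_G$ be the $G$-covering of $N$. Its components are simply connected.
So $H^2(N;\Z G)\cong H_1(N_G,\partial N_G)$ injects into $H_0(\partial N_G)$, and a class is determined by its values on the boundary components.
The module $H_1(N,F;\Z G)$ is generated by the differences $[D_1]-[D_2]$ of distinct components of $\Omega_0$.
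It suffices to treat one such difference.

Choose small closed disks $\Delta_i\subset D_i\cap\C$.
Choose a fold map $\Psi\in C_c^\infty(\C)$ and a closed disk $\Delta$ with $\Psi^{-1}(\Delta)=\Delta_1\cup\Delta_2$, where $\Delta_1$ and $\Delta_2$ map diffeomorphically with degrees $1$ and $-1$.
In the proof of Proposition \ref{map}, arrange that $f_k=f$ on $\Delta_1\cup\Delta_2$.
Let $\Delta'$ be a closed disk in the interior of $\Delta$.
By \eqref{chain} and almost everywhere convergence, the area in $\Delta'$ covered by $\Psi\circ f_k$ on $\Omega\setminus(\Delta_1\cup\Delta_2)$ tends to zero.
Fix a large $k$ and put $v=\Psi\circ f_k$.
For $w$ in a set of positive measure, $v^{-1}(w)$ consists of a positive point in $D_1$ and a negative point in $D_2$.

Take a countable simplicial model of $BG$ containing $N$, with universal cover $EG$.
Choose a lift of each vertex, assign the value $\bar v(g)$ to its translate by $g$, and extend affinely to a map $\Xi:EG\to\C$.
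Since $\bar v$ is Dirichlet, the images of the lifts of any one triangle have finite total area.
So for almost every $w$, counting preimages of $w$ with signs defines a cocycle $u_w\in Z^2(BG;\Z G)$.

Let $z$ be a bounded $2$-cycle in $EG$ lying over a finite subcomplex of $BG$.
The function $w\mapsto\langle u_w,z\rangle$ is integrable, and
\begin{equation}\label{stokes}
\int_\C\langle u_w,z\rangle\,d\kappa\wedge d\lambda=\langle\delta\beta,z\rangle,\qquad \beta(e)=\int_e\Xi^*(\kappa\,d\lambda).
\end{equation}
The cochain $\beta$ is square summable over the finite subcomplex.
If \eqref{stokes} vanishes for all test functions, then $\langle u_w,z\rangle=0$ for almost every $w$.
We consider three kinds of cycles.

If $z$ is square summable, then $\langle\delta\beta,z\rangle=\langle\beta,\partial z\rangle=0$.
Using countable dense sets of such cycles, we see that almost every $u_w$ vanishes on all of them.
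It then vanishes on all $\D(G)$-cycles, so it is a coboundary over $\D(G)$.

If $z$ is a plane over $T$, then $\langle\delta\beta,z\rangle$ is the limit of the values $b_r$ of $\beta$ on the boundaries of concentric squares of side $2r$.
By Cauchy--Schwarz $\sum|b_r|^2/r<\infty$, so the limit is zero.

Finally, let $z$ be a component $D$ of $\Omega$.
By the Poincar\'e inequality, $\kappa\circ\Xi-\kappa\circ v\in W^{1,2}(D)$, and likewise for $\lambda$.
So \eqref{stokes} equals $\int_Dv^*(d\kappa\wedge d\lambda)$.
It follows that $\langle u_w,D\rangle$ is almost everywhere the signed count of $v^{-1}(w)\cap D$.

A suitable $u_w$ therefore has the required properties.
\end{proof}

\section{Filling the cusps}\label{sec:fill}
In this section we prove Theorem \ref{fill}.

\subsection{Duality in the infinite cyclic covering}
Let $\tW$ be the infinite cyclic covering of $W$, with deck transformation $t$ and fundamental group $\Gamma$.
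By duality $H_1(\partial W)\cong H_1(W)$, so $\partial\tW=F\times\mathbb R$.
The map $t-1$ is invertible on $\widetilde H_*(\tW;\Z)$, which is finitely generated over $\Z[t^{\pm1}]$.
Hence this module is annihilated by some $P\in\Z[t]$ with $P(1)=1$.
In particular, $H^2(\tW;\Q)$ is finite dimensional, and $t^q-1$ is invertible on it for every prime power $q$.

Define the rational derived series by $\Gamma^{(0)}=\Gamma$ and $\Gamma^{(n+1)}=\ker(\Gamma^{(n)}\to H_1(\Gamma^{(n)};\Q))$. Put
\[G_n=\Gamma/\Gamma^{(n)},\qquad G=\Gamma\Big/\bigcap_n\Gamma^{(n)},\qquad \D_n=\D(G_n),\qquad\D=\D(G).\]
These groups are locally indicable, and $t$ acts on them.
For a $\Q G_n$-module $V$, put $\hH^i(V)=\varinjlim_m H^i(G_m;V)$.

\begin{lem}\label{low}
We have $\hH^1(V)=H^1(G;V)=H^1(\tW;V)$ and $H_1(\tW,F;V)=H_1(BG,F;V)$.
The map $\hH^2(V)\to H^2(\tW;V)$ is injective.
For $V=\Q G_n$, its image contains every class which vanishes over $\D_n$.
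\end{lem}
\begin{proof}
A crossed homomorphism $\Gamma\to V$ is a homomorphism on $\Gamma^{(n)}$, so it kills $\Gamma^{(n+1)}$.
This gives the statement on $H^1$, and dualizing gives the one on $H_1$.
If an extension of $G_m$ by $V$ splits over $\Gamma$, the splitting kills $\Gamma^{(m+1)}$ for the same reason. This gives injectivity.
A class which vanishes over $\D_n$ is the Bockstein of an element of $H^1(\tW;\D_n/\Q G_n)=\hH^1(\D_n/\Q G_n)$.
\end{proof}

Let $R$ be one of $\Q$, $\Q G$, $\Q G_n$ and $\D_n$.
There is an exact sequence of skew Laurent polynomials, Laurent series and two-sided series,
\[0\to R[t^{\pm1}]\to R(\!(t)\!)\oplus R(\!(t^{-1})\!)\to R[\![t^{\pm1}]\!]\to0 .\]
The cohomology of $W$ with coefficients in the last term is $H^*(\tW;R)$.
The connecting map and Poincar\'e duality give Milnor's map
\[\mathsf D:H^i(\tW;R)\to H^{i+1}(W;R[t^{\pm1}])\cong H_{3-i}(\tW,F;R).\]
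It is natural in $R$ and equivariant for $G\rtimes\langle t\rangle$.
With suitable signs it is compatible with Poincar\'e duality on $F$.

\begin{lem}\label{milnor}
The kernel of $\mathsf D$ is a divisible $\Q[t^{\pm1}]$-module. For $R=\Q$ and $R=\D_n$, the map $\mathsf D$ is an isomorphism.
\end{lem}
\begin{proof}
The kernel is the image of the cohomology with coefficients in the middle term, where all nonzero elements of $\Q[t^{\pm1}]$ are invertible.
The group $G_n\rtimes\Z$ is poly-(torsion-free abelian), and $W$ is acyclic relative to a loop generating $H_1(W)$.
By \cite[Proposition 2.10]{COT}, $W$ is therefore acyclic over the field of fractions of $\Q[G_n\rtimes\Z]$.
This field embeds in both $\D_n(\!(t)\!)$ and $\D_n(\!(t^{-1})\!)$. The case $R=\Q$ is the same.
\end{proof}

As for a $3$-manifold, it follows that $H_1(F;R)\to H_1(\tW;R)$ has half rank for $R=\Q$ and $R=\D_n$.
Theorem \ref{fill} is trivial if $g=0$.
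If $g=1$, then $h$ would preserve a line in $H_1(F;\Q)$, contradicting $\det(h_*-1)=\pm1$.
So we assume $g\ge2$. Then $\pi_1F$ has nontrivial image in $G_1$.

\begin{lem}
The natural map $\phi:\pi_1F\to G$ is Lagrangian.
\end{lem}
\begin{proof}
The class $[F]\in H_2(\tW;\Z)$ is $t$-invariant, hence zero. So $L_\phi$ is isotropic.
Let $Y\subset BG$ be a finite subcomplex containing $F$.
By Lemma \ref{low}, the rank of $H_1(F;\D_n)\to H_1(Y;\D_n)$ is at least $g-1$ for $n\ge1$.
By Theorem \ref{JL} the same holds over $\D$.
As $Y$ is arbitrary, Lemma \ref{rational} gives $\dim L_\phi\ge g-1$, which is half of the total dimension.
\end{proof}

Let $N$ and $T$ be given by Theorem \ref{unif}, and extend $h$ over $N$.
The mapping torus of $N$ maps to $B(G\rtimes\Z)$.
Passing to mapping cylinders and infinite cyclic coverings, we regard $N$ as a $t$-invariant subspace of $BG$ and of each $BG_m$, up to homotopy.
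Put
\[\hH^i_T(V)=\varinjlim_mH^i(BG_m,T;V).\]
The space $\hH^2_T(\Q)$ is finite dimensional by Lemma \ref{low}.

By \cite{LL}, $\dim H_1(N;\D)=-\chi(N)=g-1$.
The image of $H_1(F;\D)$ already has this dimension, so $H_1(N,F;\D)=0$.
Consequently, for all large $n$,
\begin{equation}\label{large}
H_1(N,F;\D_n)=0,\quad\text{and the group of each torus of $T$ injects into }G_n .
\end{equation}

\subsection{An equivariant section}
The classes in Theorem \ref{unif}(2) involve choices, and they live on $G$ rather than on some $G_m$.
We first approximate them by classes in $\hH^2$, and then use Lemma \ref{milnor} to remove the choices.

\begin{lem}\label{cont}
Let $u\in H^2(G;\Q G)$ vanish in $H^2(G;\D)$, and also in $H^2(\tW;\D_n)$ for all large $n$.
Let $\hat u\in\hH^2(\Q G_n)$ be the class with the same image in $H^2(\tW;\Q G_n)$.
If $Y\subset BG$ is a finite subcomplex, then $u$ and $\hat u$ agree in $H^2(Y;\Q G_n)$ for all large $n$.
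\end{lem}
\begin{proof}
Up to homotopy, $W$ is a finite complex and $BG$ is obtained from $\tW$ by attaching cells of dimension at least $2$.
Let $Y_0\subset\tW$ be the $1$-skeleton of $Y$.
The boundary matrices of $C_*(W;\D_n[t^{\pm1}])$ have size and degree bounded independently of $n$.
The Euclidean algorithm puts them in echelon form in a bounded number of steps.
So a solvable system with right side of bounded degree has a solution of bounded degree.
Hence there is a finite complex $Y_1$ with $Y_0\subset Y_1\subset\tW$ such that, for every $n$, a $\D_n$-cycle in $Y_0$ which bounds in $\tW$ bounds in $Y_1$.

Represent $u$ by a cocycle.
For large $n$, Theorem \ref{JL} gives a $\D_n$-cochain $v'$ on $Y\cup Y_1$ with $\delta v'=u$.
There is also a $\D_n$-cochain $v$ on $\tW$ with $\delta v=u$.
The difference $v'-v$ is a cocycle on $Y_1$, so its restriction to $Y_0$ extends to a cocycle on $\tW$.
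We may thus assume that $v=v'$ on $Y_0$.
Modulo $\Q G_n$, the cochain $v$ is a cocycle on $\tW$, hence on $BG$ by Lemma \ref{low}, and $\delta v$ represents $\hat u$.
On $Y$ we have $\delta v=\delta v'=u$.
\end{proof}

Fix a finite subcomplex $Y\subset BG$ containing $N$ in which $P(t)H_1(N;\Z)$ dies.
We write $\varepsilon$ for all maps induced by augmentation.

\begin{prp}\label{section}
For sufficiently large $n$ there is a $t$-equivariant linear map $s:H_1(N,F;\Q)\to\hH^2_T(\Q)$ with the following properties.
\begin{enumerate}
\item The restriction of $s(a)$ to $(N,T)$ is the Poincar\'e dual of $a$.
\item The image of $s(a)$ in $H^2(\tW;\Q)\cong H_1(BG,F;\Q)$ is the image of $a$.
\item If $a\in H_1(N,F;\Z)$, then $s(a)|_{(Y,T)}$ comes from an integral class which restricts on $(N,T)$ to the integral Poincar\'e dual of $a$.
\item Each $s(a)$ equals $\varepsilon(\hat u)$ for some $\hat u\in\hH^2_T(\Q G_n)$ which vanishes in $\hH^2_T(\D_{n-1})$.
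\end{enumerate}
\end{prp}
\begin{proof}
Choose generators $a_1,\dots,a_r$ of the module $H_1(N,F;\Z G)$, and classes $u_i$ as in Theorem \ref{unif}(2).
The elements $\mathsf D(u_i|_{\tW})$ and $a_i$ have the same boundary in $H_0(F;\Q G)$.
So they agree in $H_1(BG,F;\Q G)$, and hence in $H_1(\tW,F;\Q G_n)$.
By \eqref{large} and Lemma \ref{milnor}, $u_i$ vanishes in $H^2(\tW;\D_n)$ for large $n$.
Fix $n$ such that \eqref{large} holds for $n-1$ and $n$, and such that the classes $\hat u_i$ of Lemma \ref{cont} agree with $u_i$ on $Y$.

Let $\mathcal K$ be the kernel of $\mathsf D$ on $H^2(\tW;\Q G_n)$.
It vanishes over $\D_n$, so $\mathcal K\subset\hH^2(\Q G_n)$.
Let $\mathcal V\subset\hH^2(\Q G_n)$ consist of the classes which $\mathsf D$ sends into the image of $H_1(N,F;\Q G_n)$.
It is $t$-invariant, and it is generated over $\Q G$ by $\mathcal K$ and the $\hat u_i$.

The module $H^2(T;\Q G_n)$ is a permutation module for $t$, so it has no nonzero divisible submodule.
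Hence $\mathcal K$ vanishes on $T$. So do the $\hat u_i$.
Since $H^1(T;\Q G_n)=0$, we may regard $\mathcal V$ as a submodule of $\hH^2_T(\Q G_n)$.
The map $\varepsilon:\mathcal V\to\hH^2_T(\Q)$ kills $\mathcal K$, because its target is finite dimensional.
It therefore induces a $G$-invariant and $t$-equivariant map on $H_1(N,F;\Q G_n)$.
This factors through the coinvariants $H_1(N,F;\Q)$ and defines $s$.

Properties (1) and (3) hold for the generators $\varepsilon(a_i)$, since $\hat u_i$ and $u_i$ agree on $(Y,T)$.
Property (2) is the naturality of $\mathsf D$.
For (4), the image of $\mathcal V$ in $\hH^2(\D_{n-1})$ is zero by \eqref{large} and Lemmas \ref{low} and \ref{milnor}, and $H^1(T;\D_{n-1})=0$.
\end{proof}

\subsection{Invariant slopes}
Let $T_1,\dots,T_\tau$ be the components of $T$.
Using the connecting map $\delta:H^1(T;\Q)\to\hH^2_T(\Q)$, define the $h$-invariant subspace
\[A=\delta^{-1}(\operatorname{im}s)\subset H^1(T;\Q).\]

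\begin{prp}\label{slopes}
The space $A$ is a direct sum of lines, one in each $H^1(T_j;\Q)$.
\end{prp}
\begin{proof}
We may assume that $\tau\ge1$.

\emph{Step I: $\dim A\ge\tau$.}
Let $k_F$ and $k_T$ be the dimensions of the kernels of restriction from $H^1(N;\Q)$ to $F$ and to $T$.
Let $I\subset H^1(N;\Q)$ be the image of $H^1(G;\Q)$, and let $I_0\subset I$ consist of the classes vanishing on $F$.
Then $\dim I=g+\dim I_0$.
Since $\ker\delta=I|_T$, we have $\dim\ker\delta\ge g+\dim I_0-k_T$.
By Proposition \ref{section}(2), $s(a)\in\operatorname{im}\delta$ exactly when $a$ dies in $H_1(BG,F;\Q)$.
Such $a$ form a space of dimension $k_F-\dim I_0$, and $s$ is injective.
Thus $\dim A\ge g+k_F-k_T$.
This number is $\tau$, because
\[g-1=\chi(N,F)=b_1(N,T)-b_1(N,F)=(k_T+\tau-1)-k_F .\]

\emph{Step II: isotropy.}
Let $T'$ be a union of components of $T$ invariant under $h^q$, where $q$ is a prime power.
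We claim that $\langle\alpha_1\cup\alpha_2,[T']\rangle=0$ for $\alpha_1,\alpha_2\in A$.

Since $t^q-1$ is invertible on $\hH^2(\Q)$, all classes in $\hH^2(\Q)$ vanish on $[T']$.
So $[T']=\partial E$ for a rational $3$-chain $E$ in $BG_m$, for any $m$.
Take $m$ large.
By Proposition \ref{section}(4) there are, for $i=1,2$, cocycles $u_i\in Z^2(BG_m,T;\Q G_{n-1})$ which lift to relative cocycles with coefficients in $\Q G_n$, and cochains
\[v_i\in C^1(BG_m,T;\D_{n-1}),\qquad\psi_i\in C^1(BG_m;\Q),\]
such that $u_i=\delta v_i$, $\varepsilon(u_i)=\delta\psi_i$, and $\psi_i|_T$ represents $\alpha_i$.

We form products using the invariant pairing $(x,y)\mapsto x^*y$ on the coefficients.
The chain $u_1\cap E$ is a $1$-cycle, since $u_1$ vanishes on $T$.
Its class lies in the image of $H_1(G_m;\Q G_n)\to H_1(G_m;\Q G_{n-1})$.
This map is zero by the definition of $\Gamma^{(n)}$.
So $u_1\cap E=\partial c$ for a $2$-chain $c$ over $\Q G_{n-1}$. Now
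\[\langle\delta v_1\cup v_2,E\rangle=v_2(\partial c)=u_2(c)\in\Q G_{n-1},\qquad
\langle\delta\psi_1\cup\psi_2,E\rangle=\psi_2(\partial\varepsilon c)=\varepsilon(u_2(c)).\]
Symmetrically, $\langle v_1\cup\delta v_2,E\rangle$ lies in $\Q G_{n-1}$ and has augmentation $\langle\psi_1\cup\delta\psi_2,E\rangle$.
Subtracting,
\[\langle\alpha_1\cup\alpha_2,[T']\rangle=\langle\delta(\psi_1\cup\psi_2),E\rangle=\varepsilon\langle\delta(v_1\cup v_2),E\rangle=0,\]
because $v_1$ and $v_2$ vanish on $T$.

\emph{Step III: splitting.}
Taking $T'=T$, we see that $A$ is Lagrangian in $H^1(T;\Q)$.
For general $T'$ as above, $1_{T'}A$ annihilates $A$, so $1_{T'}A\subset A$.
By the Chinese remainder theorem, each $T_j$ is an intersection of such sets $T'$.
So $A$ splits over the components of $T$, and each summand is a line.
\end{proof}

The line in $H^1(T_j;\Q)$ annihilates a unique slope on $T_j$.
Let $N'$ be the Dehn filling of $N$ along these slopes.
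They are permuted by $h$, so $h$ extends over $N'$.

\begin{proof}[Proof of Theorem \ref{fill}]
The statement about kernels holds because $\pi_1N$ injects into $G$.
Since $H_1(N';\Z)$ is finitely generated, it remains to show that for each prime $p$ an invariant class $\xi\in H^1(N';\F_p)$ is zero.
Such a class vanishes on $F$, and $\xi(P(t)y)=\xi(y)$ for all $y$.

Let $y\in H_1(T;\Z)$, and write $P(t)y=\partial z$ with $z\in H_2(Y,T;\Z)$.
By Proposition \ref{section}(3), the functional $a\mapsto\langle s(a),z\rangle$ is integral on $H_1(N,F;\Z)$.
By duality and Proposition \ref{section}(1), it equals $\langle s(a),z'\rangle$ for some $z'\in H_2(N,T;\Z)$.
Then $A$ annihilates $\partial(z-z')$, which is therefore a sum of multiples of the filling slopes.
Also $\partial z'$ dies in $N$.
So $P(t)y$ dies in $N'$, and $\xi$ vanishes on $T$.

Thus $\xi|_N$ is dual to a class $z\in H_2(N;\F_p)$, and by invariance it is also dual to $P(t)z$.
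The integral Bockstein of $P(t)z$ dies in $Y$.
So the image of $P(t)z$ in $H_2(Y;\F_p)$ lifts to a class $\tilde z\in H_2(Y;\Z)$.
By Proposition \ref{section}(3),
\[\xi(a)\equiv\pm\langle s(a),\tilde z\rangle\pmod p\qquad\text{for all }a\in H_1(N,F;\Z).\]
By Proposition \ref{section}(2), $s(P(t)a)$ vanishes in $\hH^2(\Q)$.
Hence $\xi(a)=\xi(P(t)a)=0$. Since $H_1(N)$ surjects onto $H_1(N')$, we get $\xi=0$.
\end{proof}

\section{Replacing the fiber by a handlebody}\label{sec:handle}
In this section we prove Theorem \ref{handle}.

\subsection{Admissible pairs}
Let $N$ be a compact $3$-manifold without closed components, and let $h$ be a diffeomorphism of $N$.
We call $(N,h)$ \emph{admissible} if, for every prime $p$, the number $1$ is not an eigenvalue of $h$ on $H_2(N;\F_p)$ or on $H_1(\partial N;\F_p)$.
By duality it is then not an eigenvalue on $H^1(N;\F_p)$.
For connected $N$ with connected boundary, admissibility is equivalent to the hypothesis of Theorem \ref{handle}.
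A pair is admissible exactly when each component is admissible for its first return map.

\begin{lem}\label{sub}
Let $(N,h)$ be admissible.
Let $N_1\subset N$ be a compact invariant submanifold of codimension $0$ such that each component of $N\setminus N_1$ meets $\partial N$.
Then $1$ is not an eigenvalue on $H_2(N_1;\F_p)$, and each component of $N_1$ has connected boundary.
If moreover $h|_{\partial N}$ extends over a compression body with inner boundary $(\partial N_1,h)$, then $(N_1,h)$ is admissible.
\end{lem}
\begin{proof}
Since $H_3(N,N_1)=0$, the group $H_2(N_1;\F_p)$ injects into $H_2(N;\F_p)$.
If $\Z$ acts on a finite set $X$ with $k$ orbits, then
\begin{equation}\label{orbits}
\dim(\F_p^X/\text{constants})^{\Z}=
\begin{cases}k&\text{if $p$ divides all orbit lengths},\\ k-1&\text{otherwise}.\end{cases}
\end{equation}
If $X$ is the set of boundary components of a component of $N_1$, the module $\F_p^X/\text{constants}$ embeds in $H_2$. So $X$ is a point.
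Under the last hypothesis, $H_1(\partial N_1)$ is a subquotient of $H_1(\partial N)$.
\end{proof}

\begin{lem}\label{irred}
In Theorem \ref{handle} we may assume that $N$ is irreducible, without changing $h|_{\partial N}$ or the kernel of $\pi_1\partial N\to\pi_1N$.
\end{lem}
\begin{proof}
We may assume that $F=\partial N$ is not a sphere.
Write $N=N_0\#Z$ with $N_0$ irreducible and $Z$ closed.
Since $H^1(N_0,F;\Z\pi_1N_0)\cong\pi_2N_0=0$, the image of $\pi_1F$ lies in no proper free factor of $\pi_1N_0$.
So $\pi_1N_0$ is the smallest free factor of $\pi_1N$ containing this image, and $h_*$ preserves it.
By Waldhausen's theorem, $h|_F$ extends over $N_0$ and induces this automorphism.
Finally, $H_1(N_0;\F_p)$ is an invariant subspace of $H_1(N;\F_p)$.
\end{proof}

\subsection{Decompositions along annuli}
Let $(N,h)$ be admissible, with $F=\partial N$.
Let $\mathcal A$ be an invariant family of disjoint properly embedded annuli with an invariant co-orientation.
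The components of $N$ cut along $\mathcal A$ are called \emph{blocks}.
For a block $b$, put $F_b=b\cap F$. The annuli in $\partial b$ form its \emph{frontier}.
An annulus is \emph{flipped} if its first return map exchanges its two boundary circles.

A cohomology class on a block which vanishes on the frontier extends by zero over $N$. Hence:
\begin{equation}\label{zero}
\text{a class in $H^1(b;\F_p)$ which is fixed by the return map and vanishes on the frontier is zero.}
\end{equation}

\begin{lem}\label{source}
There is a block $b$ for which $F_b$ is connected.
\end{lem}
\begin{proof}
We may assume that $N$ is connected.
Let $\mathcal G$ be the graph dual to $\mathcal A$ in $N$, and let $\mathcal G'$ be the graph dual to $\partial\mathcal A$ in $F$.
Neither has an invariant class in $H^1$, so both quotient graphs are trees.
The natural map $\mathcal G'\to\mathcal G$ is onto, and two-to-one on edges.
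Put $B^i=C^i(\mathcal G';\F_p)/C^i(\mathcal G;\F_p)$.
The kernel of $B^0\to B^1$ embeds in $H^1(\mathcal G;\F_p)$, so
\begin{equation}\label{count}
\dim(B^0)^h\le\dim(B^1)^h .
\end{equation}

Let $e_1$ and $e_2$ be the numbers of orbits of unflipped and flipped annuli.
The right side of \eqref{count} is $e_1$ for odd $p$, and $e_1+e_2$ for $p=2$.
There are $e_1+e_2+1$ orbits of blocks. Choose one block $b$ in each, and let $k_b$ be the number of orbits of its return map on $\pi_0F_b$.
The tree $\mathcal G'/h$ has $2e_1+e_2$ edges, so $\sum(k_b-1)=e_1$.
Thus at most $e_1$ of the chosen blocks have $k_b>1$.
By \eqref{orbits} and \eqref{count}, no odd prime divides all orbit lengths in any $\pi_0F_b$, and $2$ does so for at most $e_2$ of the chosen blocks.
Some block therefore has a single orbit, of length $1$.
\end{proof}

A block is \emph{periodic} if its return map is isotopic, preserving the frontier, to a map of finite order.

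\begin{lem}\label{periodic}
Let $b$ be a block with $F_b$ connected, whose return map has finite order $n$.
Then $F_b$ can be compressed equivariantly to a union of spheres and of a surface which is equivariantly diffeomorphic, relative to its boundary, to the frontier of $b$.
\end{lem}
\begin{proof}
Let $O$ be the underlying manifold of $b/(\Z/n)$, and let $S$ be the singular set, a properly embedded $1$-manifold.
Let $\chi:H_1(O\setminus S)\to\Z/n$ classify the covering.
Write $\partial O=Q\cup Q'$, where $Q$ is the image of $F_b$ and $Q'$ is the image of the frontier.
The surface $Q$ is planar, since $1$ is not an eigenvalue on $H_1(F;\Q)$.
As $F_b$ is connected, the values of $\chi$ on the boundary circles of $Q$ and on loops around its cone points generate $\Z/n$.
An unflipped annulus maps to an annulus in $Q'$. A flipped annulus maps to a disk with two cone points of order $2$.

\emph{Step I: if the frontier contains a flipped annulus, then $Q$ has a cone point of order exactly $2$.}
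Use $\F_2$ coefficients.
A class in $H^1(O)$ vanishing on $Q'$ pulls back to zero on $b$ by \eqref{zero}, so it factors through $\chi$.
It vanishes on the generators just mentioned, so it is zero.
Hence $H_1(O,Q')$ injects into $H_0(Q')$.

Suppose that $Q$ has no cone point of order $2$, and let $Z\neq\emptyset$ be the union of the singular arcs of order $2$.
Each component of $Q'$ contains zero or two of their endpoints, so $[Z]=0$ in $H_1(O,Q')$.
By duality there is $\xi\in H^1(O\setminus Z)$ which vanishes on $Q$ and is nonzero on the meridians of $Z$.
Its pullback extends to an invariant class on $b$.
This class vanishes on $F_b$, hence on the frontier, so it is zero by \eqref{zero}.
Then $\xi$ factors through $\chi$ and vanishes on $Q$, so $\xi=0$. This is a contradiction.

\emph{Step II: choosing arcs.}
The singular arcs pair the cone points of $Q$ of order at least $3$, with opposite values of $\chi$.
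The number of cone points of order $2$ in $Q$ is even, and we pair them arbitrarily.
The annuli of $Q'$ give pairs of boundary circles $(c_i,c_i')$, $1\le i\le k$, again with opposite values of $\chi$.
Join the members of each pair by disjoint arcs in $Q$.
Close up the arc from $c_i$ to $c_i'$ through its annulus to obtain a loop $m_i$.
We claim that the arcs can be chosen with $\chi(m_i)=0$ for all $i$.

Apply Dehn twists to the whole system of arcs, along curves in $Q$ enclosing $c_i$ alone, or $c_i$ and $c_j$, or $c_i$ and one cone point $x$.
In this way we can add to $(\chi(m_i))_i\in(\Z/n)^k$ any combination of the vectors
\[\chi(c_i)\mathbf e_i,\qquad\chi(c_j)\mathbf e_i+\chi(c_i)\mathbf e_j,\qquad\chi(x)\mathbf e_i .\]
These generate $(\Z/n)^k$, since modulo each prime factor of $n$ some $\chi(c_i)$ or $\chi(x)$ is a unit.
This proves the claim.

\emph{Step III: compressing.}
If there are flipped annuli, reserve one pair of cone points of order $2$.
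Around every other pair and its arc, take a curve in $Q$.
It has $\chi=0$, and we compress along its lifts.
A pair of cone points then gives spheres.
The pair $(c_i,c_i')$ gives annuli, and $\chi(m_i)=0$ identifies them equivariantly, relative to the boundary, with the corresponding frontier annuli.

If there are no flipped annuli, only spheres remain.
Otherwise the rest of the quotient is a sphere with the two reserved cone points and some holes, each with $\chi=0$.
Separate the holes from one another by parallel curves, each of which separates the two cone points.
These curves have $\chi$ of order $2$.
Compress along their lifts, extending the action over the disks by rotation.
In the quotient, each hole now bounds a disk with two cone points of order $2$.
Its preimage is an equivariant copy of the corresponding flipped annuli.
\end{proof}

\begin{prp}\label{blocks}
Suppose that each block is periodic, or is an $I$-bundle whose frontier is a union of components of the vertical boundary.
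Then $h|_F$ extends over a union of handlebodies.
\end{prp}
\begin{proof}
We use induction on the number of blocks.
Take $b$ as in Lemma \ref{source}, and let $N_1$ be obtained from $N$ by removing the orbit of $b$.
We claim that $h|_F$ extends over a compression body with inner boundary $(\partial N_1,h)$.
If $b$ is periodic, this follows from Lemma \ref{periodic} after an isotopy of $h$.
If $b$ is an $I$-bundle with a vertical boundary component in $F$, it is built from collars of its frontier with $0$-handles and $1$-handles, and the claim is clear.
In the remaining case $b$ is a twisted $I$-bundle with horizontal boundary $F_b$.
The unique nonzero class in $H^1(b;\F_2)$ vanishing on $F_b$ then contradicts \eqref{zero}.

By Lemma \ref{sub}, $(N_1,h)$ is admissible.
By induction we can replace $N_1$ by handlebodies, and their union with the compression body is a union of handlebodies.
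\end{proof}

\subsection{The proof of Theorem \ref{handle}}
We use induction on the genus of $F=\partial N$.
Genus $0$ is trivial. Genus $1$ is impossible, since $h$ would preserve a line in $H_1(F;\Q)$.
By Lemma \ref{irred} we may assume that $N$ is irreducible.

Suppose that $F$ is compressible.
Its characteristic compression body is unique up to isotopy \cite{Bon}, so we may assume that $h$ preserves it.
By Lemma \ref{sub}, the complementary components are admissible and have connected boundaries, of smaller genus.
By induction we can replace them equivariantly by handlebodies, and we are done.

Suppose that $F$ is incompressible.
We may assume that $h$ preserves the characteristic submanifold \cite{JS,Joh}. Let $\mathcal A$ consist of the annuli in its frontier.
By Lemma \ref{sub}, each block $b$ has connected boundary.
There are three possibilities.
\begin{enumerate}
\item The block $b$ is an $I$-bundle with vertical frontier.
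\item The surface $\partial b$ is a torus. Let $b_0$ be a collar of it.
\item The piece $b_0\subset b$ adjacent to $\partial b$, cut off by the frontier tori, is acylindrical and atoroidal relative to its frontier.
By Thurston's uniformization theorem and Mostow rigidity, the return map is isotopic on $b_0$ to a map of finite order \cite{Mor,Bon}.
\end{enumerate}
Let $E$ be the union of the closures of $b\setminus b_0$ over the blocks of the last two kinds.
By Lemma \ref{sub}, each component of $E$ is bounded by one torus.
Replace it by a solid torus whose meridian is the slope that is rationally null-homologous in $E$.
The map $h$ extends over the resulting manifold $N^*$.

We check that $N^*$ is admissible. Work with generalized $1$-eigenspaces over $\F_p$.
The $p$-torsion of $H_1(E;\Z)$ is a quotient of $H_2(E;\F_p)$, so $h_*-1$ is invertible on the torsion of $H_1(E;\Z)$.
Hence, within the generalized $1$-eigenspace of $H_1(\partial E;\F_p)$, the span of the meridians is contained in the kernel of the map to $H_1(E;\F_p)$.
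Both subspaces are Lagrangian there, so they are equal.
An invariant class in $H^1(N^*;\F_p)$ therefore restricts on $N\setminus E$ to a class which extends over $N$.
This restriction is zero, and so is the class itself.

Blocks of the third kind become periodic in $N^*$.
A block of the second kind becomes a solid torus.
If its annuli are meridional, then $F$ is compressible in $N^*$, and we have already treated that case.
Otherwise the return map preserves two distinct slopes, so it acts as $\pm1$ on $H_1(\partial b)$, and the block is periodic.
Proposition \ref{blocks} completes the proof.\qed

\section{The main theorem and applications to concordance}\label{sec:app}
\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{handle} to the manifold given by Theorem \ref{fill}.
\end{proof}

We use the following results on fibered knots in $S^3$ from \cite{AR}, which build on \cite{CG,Miy}.
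\begin{enumerate}
\item[(a)] The relation $\le_h$ is a partial order, and predecessors of fibered knots are fibered.
We have $J\le_hK$ if and only if the monodromy of $K$ compresses to that of $J$.
Any compression of the monodromy of $K$ to a connected surface yields the monodromy of such a knot $J$ \cite[Theorem 1.7 and Section 2]{AR}.
\item[(b)] A fibered knot has finitely many predecessors, and an algorithm finds them \cite[Corollary 1.11]{AR}.
\item[(c)] If $K_1,\dots,K_r$ are prime minimal fibered knots with $U\le_hK_1\#\cdots\#K_r$, then they can be grouped in pairs $J,-J$. This is a case of \cite[Theorem 1.13]{AR}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{equiv}]
Clearly (5) implies (1), and (1) implies (2).
A locally flat disk has a normal bundle \cite{FQ}. In a homology ball, its exterior is a homology circle bounded by the $0$-surgery.
So (2) implies (3) by Theorem \ref{main}.
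An extension over a handlebody is a compression of the monodromy to a disk, so (3) implies (4) by (a).
A homotopy $4$-ball with boundary $S^3$ is homeomorphic to $B^4$ \cite{FQ}, so (4) implies (5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
By (b), there is a minimal $J\le_hK$, and it is topologically concordant to $K$ by \cite{FQ}.
The prime summands of a minimal fibered knot are minimal, and no two of them form a pair $J_1,-J_1$.
If $J$ and $J'$ are minimal and topologically concordant, then $U\le_hJ\#-J'$ by Theorem \ref{equiv}.
By (c), the summands of $J$ are matched with those of $-J'$, so $J=J'$.

In particular, prime minimal fibered knots generate the subgroup in question.
By Theorem \ref{equiv} and (c), the only relations among them are those saying that $J\#-J$ is slice.
Finally, (b) decides whether $U\le_hK\#-K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
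By Theorem \ref{structure} it suffices to see that $T_{p,q}$ is minimal, which is well known.
Its Alexander polynomial is a product of distinct cyclotomic polynomials, so by the Fox--Milnor condition it divides the Alexander polynomial of any concordant knot.
Hence no compression of its monodromy to a connected surface can lower the genus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inject}]
Follow the given concordance by its reverse, and let $W$ be the exterior of the result.
Then $\partial W$ fibers with fiber $F=F_J\cup-F_J$, where $F_J$ is the fiber of $J$.
If the theorem fails, a nontrivial element of the commutator subgroup $\pi_1F_J$ dies in $\pi_1W$.
By Theorem \ref{fill} and Lemma \ref{irred}, it dies in an irreducible admissible manifold $N$ with $\partial N=F$.
So $F_J$ is compressible in $N$.

Take the characteristic compression body of $F_J$ relative to its boundary \cite{Bon,CM}, which we may assume to be invariant.
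By Lemma \ref{sub} its complement is admissible, and each closed component of its inner boundary is the whole boundary of a complementary component.
Replace these components by handlebodies, using Theorem \ref{handle}.
The monodromy of $J$ then compresses to a connected surface of smaller genus.
By (a), this contradicts the minimality of $J$.
\end{proof}

\section{Appendix: The intersection theorem}
We prove Theorem \ref{inter} by induction on the complexity of rational expressions.
This method is due to Hughes and to Dicks--Herbera--S\'anchez \cite{DHS}; see also \cite{JL}.
We include the version that we need.

\subsection{Complexity}
We define terms and expressions recursively.
A \emph{term} is a formal product $\lambda gE_1^{-1}\cdots E_r^{-1}$, where $\lambda\in\C^\times$, the \emph{label} $g$ lies in $G$, $r\ge0$, and the $E_i$ are expressions with nonzero value.
An \emph{expression} is a finite formal sum of terms.
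In a product of terms, group elements can be moved to the left by conjugating subexpressions.
So every element of $\D(G)$ is the value of an expression.

Using the natural sum $\oplus$ of ordinals, define the complexity by
\[|\lambda gE_1^{-1}\cdots E_r^{-1}|=\omega^{\,\omega^{|E_1|}\oplus\cdots\oplus\,\omega^{|E_r|}},\qquad |\tau_1+\cdots+\tau_k|=|\tau_1|\oplus\cdots\oplus|\tau_k| .\]
An expression is \emph{normalized} if it, and every expression occurring in it, has a term with label $1$.
Factoring out labels from the inside outwards, we can write any nonempty expression as a group element times a normalized expression of the same complexity.

Let $B$ be a subgroup containing all labels of $E$, and let $a:B\to\Z$ be a homomorphism.
For $|\zeta|=1$, the map $g\mapsto\zeta^{a(g)}g$ extends to an automorphism $\theta_\zeta$ of $\U(B)$.
Replace each label $g$ by $z^{a(g)}g$, where $z$ is a central variable.
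By induction this gives a rational function $E(z)\in\D(B)(z)$, regular on the unit circle, with $E(\zeta)=\theta_\zeta(E(1))$.
A term is \emph{homogeneous} if all its $E_i$ are, and its degree is then $a(g)-\sum\deg E_i$.
An expression is homogeneous if its terms are homogeneous of one degree.
If $E$ is normalized and homogeneous, then $a$ kills all its labels.

\begin{lem}\label{complexity}
Each Laurent coefficient of $E(z)$ at $z=0$ has an expression of complexity at most $|E|$. The inequality is strict if $E$ is not homogeneous.
\end{lem}
\begin{proof}
We argue by induction on $E$.
Suppose that $E_i$ is not homogeneous.
A coefficient of $E_i(z)^{-1}$ is a finite sum of products of coefficients of $E_i(z)$ and of the inverse of the lowest one.
So it is a sum of terms in which every inverted expression has complexity less than $|E_i|$.
Powers of $\omega$ are not natural sums of smaller ordinals.
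It follows that each coefficient of a nonhomogeneous term $\tau$ has complexity less than $|\tau|$.
Each coefficient of a homogeneous term is the term itself or zero.
Summing over the terms of $E$ proves both statements.
\end{proof}

\subsection{The proof of Theorem \ref{inter}}
We show, by induction on the complexity of an expression for $y\in\D(G)$, that $y\in g\U(A)$ implies $y\in g\D(A)$ for all $g\in G$ and $A\le G$.
We may assume that $y\ne0$ is the value of a normalized expression $E$.
Let $B$ be generated by its labels. If $B$ is trivial, then $y$ is a scalar and the claim is clear.
Otherwise choose a surjection $a:B\to\Z$. Then $E$ is not homogeneous.

In the polar decomposition of $y$, the spectral projections of $|y|$ lie in $\vN(A)\cap\vN(B)=\vN(A\cap B)$.
The partial isometry is supported on $B\cap gA$.
So this set is a coset $b(A\cap B)$, and $y=bx$ with $x$ in the division ring $\mathcal F=\D(B)\cap\U(A\cap B)$.
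Put $x(z)=z^{-a(b)}b^{-1}E(z)$.
Its values $\theta_\zeta(x)$ on the unit circle lie in $\mathcal F$.

There are polynomials $p\ne0$ and $q$ over $\D(B)$ with $p(z)x(z)=q(z)$.
Regard the equations $p(\zeta)x(\zeta)=q(\zeta)$, $|\zeta|=1$, as a homogeneous linear system over $\mathcal F$ for the coefficients of $p$ and $q$.
Rank is unchanged by extension of division rings, so there is a nonzero solution over $\mathcal F$.
A rational function with infinitely many central zeros vanishes. Hence $x(z)\in\mathcal F(z)$, and the Laurent coefficients $x_k$ of $x(z)$ lie in $\mathcal F$.

By Lemma \ref{complexity} and the induction hypothesis, $x_k\in\D(A\cap B)$.
Now regard $p(z)\sum x_kz^k=q(z)$ as a linear system over $\D(A\cap B)$.
It too has a nonzero solution, so $x(z)\in\D(A\cap B)(z)$.
Thus $x=x(1)\in\D(A)$, and $y\in b\D(A)=g\D(A)$.\qed

\end{document}
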